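\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}

\title[A Lefschetz theorem for subvarieties of low degree]{A Lefschetz theorem for subvarieties of low degree and inequalities of Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

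\begin{abstract}
Let $X$ be a nonsingular complex projective $n$-fold with ample canonical bundle, and let $k<n$. Let $Z\subset X$ be the union of all $(n-k)$-dimensional subvarieties of canonical degree at most $s$. We prove that the primitive cohomology of $X$ in degree $k$ injects into $H^k(Z)$, up to a kernel of dimension at most $CK_X^ns^{-\delta}$, where $C,\delta>0$ depend only on $n$. So $b_k(X)$ can be comparable with $K_X^n$ only if $X$ contains an $(n-k)$-fold of bounded degree. We also show that $h^{k,0}(X)$ can be comparable with $K_X^n$ only if such subvarieties cover $X$. The dimension $n-k$ is optimal. As a corollary, the inequalities $(-1)^{n-p}\chi(\Omega_X^p)\ge0$ and $(-1)^nc_n\ge0$ hold up to $o(K_X^n)$ when the least degree of a curve, or the divisibility of $K_X$, tends to infinity. The results hold for every projective manifold if $K_X$ is replaced by an adjoint polarization.
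\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The geography problem, in the sense of Persson \cite{Per}, asks which numerical invariants occur for varieties of general type. It has two parts. One wants the inequalities which the invariants satisfy, and one wants to know what the position of the invariants says about the variety. Throughout we work over $\mathbb C$.

For $n=2$ the inequalities are those of Noether and Bogomolov--Miyaoka--Yau. A model answer to the second question is the Castelnuovo--de Franchis theorem: a surface whose irregularity is large compared with its geometric genus is fibred over a curve.

For $n=3$, Hunt \cite{Hun} asked whether the Chern ratios are bounded, and Chang and Lopez \cite{C-L} proved this for ample $K_X$. Du and Sun \cite{D-S} proved it in every dimension: all Chern numbers are at most $CK_X^n$ in absolute value. The Betti numbers can also be bounded in terms of the volume (see \cite[\S4]{Zha} and Lemma \ref{res}).

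These linear bounds do not say when a Betti number really has the order of $K_X^n$. For a hypersurface of large degree only the middle one does. For the product of a fixed $(n-k)$-fold with $k$ curves of large genus, $b_k$ does as well. We show that, outside the middle degree, subvarieties of low degree are the only possible cause, and that they detect nearly all of the primitive cohomology.

Let $P^k(X)\subset H^k(X,\mathbb C)$ be the primitive cohomology. Let $Z_{r,s}\subset X$ be the union of the $r$-dimensional subvarieties $V$ with $K_X^r\cdot V\le s$. It is closed, because Chow varieties are projective, and it may be empty.

\vspace{.3cm}
\noindent\textbf{Main Theorem} (see Theorem \ref{main})\textbf{.}
Let $X$ be a nonsingular projective $n$-fold with $K_X$ ample. Let $0\le k<n$, $s\ge1$ and $\delta=\frac1{n(2k+3)}$. There is a constant $C$, depending only on $n$, such that
\[
\dim\ker\big(P^k(X)\to H^k(Z_{n-k,s},\mathbb C)\big)\le CK_X^n\,s^{-\delta}.
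\]
If $Z_{n-k,s}\ne X$, then also $h^{k,0}(X)\le CK_X^n\,s^{-\delta}$.
\vspace{.3cm}

Thus $Z_{n-k,s}$ behaves, up to a small fraction of the volume, like the hyperplane section in the Lefschetz theorem. In particular, if $b_k(X)\ge\eta K_X^n$, then $X$ contains an $(n-k)$-fold whose degree is bounded by a polynomial in $1/\eta$, independently of $K_X^n$. The dimension $n-k$ cannot be raised (Example \ref{sharp}). We do not claim that $\delta$ is optimal.

For Chern numbers we obtain the following. If every curve on $X$ has canonical degree greater than $s$, then
\[
(-1)^{n-p}\chi(X,\Omega_X^p)\ge-CK_X^n\,s^{-1/(2n+1)}\qquad(0\le p\le n).
\]
For example, every threefold with ample canonical bundle and nonnegative Euler number contains a curve whose degree is at most an absolute constant.

\begin{remark}
These are the signs predicted for aspherical manifolds by the conjectures of Hopf and Singer. Gromov \cite{Gro} proved them for K\"ahler hyperbolic manifolds; see also \cite{Kol} and \cite{A-W}. Those works use the fundamental group. We assume nothing about the fundamental group or the curvature.

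Estimating the diagonal by the Hodge index theorem goes back to Castelnuovo, Severi and Weil. Unbalanced divisors on $X\times X$ with high multiplicity along the diagonal come from Vojta's work on curves \cite{Voj}. Differentiation in the parameter direction is the method of Ein, K\"uchle and Lazarsfeld \cite{E-K-L}. The diagonal and the Hodge norm also appear in Xu's recent bounds for Calabi--Yau varieties \cite{Xu}, which we do not use. The difficulty here is that the unbalanced linear system has base components other than the diagonal. We prove a Hodge--Riemann inequality which tolerates them, and we show that they matter only along $Z_{1,s}$ and along a set of small degree.
\end{remark}

In Section 2 we collect facts on polarizations and multiplier ideals. In Section 3 we prove the Hodge--Riemann inequality. In Section 4 we construct the linear system and prove the Main Theorem. In Section 5 we write out the inequalities of Chern classes.

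\section{\textbf{Polarizations, volumes and multiplier ideals}}

The letter $C$ denotes positive constants which depend only on $n$, unless stated otherwise. Line bundles are written additively, and pullbacks are often omitted.

Call a line bundle $H$ on a nonsingular projective $n$-fold $X$ \emph{admissible} if $H$ and $H-K_X$ are very ample and $T_X(H)$ is globally generated. Adding a globally generated line bundle preserves admissibility.

\begin{lemma}\label{adm}
(1) If $L$ is very ample, then $K_X+(2n+2)L$ is admissible. If $K_X$ is ample, then $mK_X$ is admissible for some $m$ depending only on $n$.

(2) Let $H$ be admissible and let $M$ be any line bundle. The sheaf of first order differential operators from $M$ to $M+H$ is globally generated.
\end{lemma}
\begin{proof}
(1) The bundle $K_X+(n+1)L$ is globally generated and $K_X+(n+2)L$ is very ample \cite[Example 1.8.23]{Laz}. Moreover $\Omega_X(2L)$ is globally generated and $T_X(K_X)=\Omega_X^{n-1}$. If $K_X$ is ample, a multiple depending only on $n$ is very ample \cite{Dem}.

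(2) This sheaf is an extension of $T_X(H)$ by $\cO_X(H)$, and $H^1(X,H)=0$.
\end{proof}

Given $H$, put $\deg W=\sum H^{\dim W_i}\cdot W_i$ for a closed set $W$ with irreducible components $W_i$. We say that a cohomology class \emph{vanishes along $W$} if it pulls back to zero on every nonsingular projective variety which maps into $W$.

\begin{lemma}\label{res}
Let $H$ be admissible and let $W\subset X$ be closed. The classes in $H^k(X,\mathbb C)$ which vanish along $W$ form a Hodge substructure of codimension at most $C\deg W$. In particular $b_k(X)\le CH^n$.
\end{lemma}
\begin{proof}
We may assume that $W$ is a variety. It suffices to bound the rank of
\begin{equation}\label{eq:res}
H^q(X,\Omega^p_X)\to H^q(W,\Omega_X^p\otimes\cO_W).
\end{equation}
Put $E_0=\Omega_X^p$, so that $E_0^*(nH)$ is globally generated. Suppose that $E_i^*(m_iH)$ is globally generated, with $m_i\ge1$. Then $\operatorname{rk}E_i+n$ general sections generate it. They give an exact sequence of vector bundles
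\[
0\to E_i\to G^i\to E_{i+1}\to0,\qquad G^i=\cO_X(m_iH)^{\oplus(\operatorname{rk}E_i+n)}.
\]
The bundle $F=E_{i+1}(-m_iH)$ is globally generated of rank $n$, and $F^*=\bigwedge^{n-1}F\otimes(\det F)^{-1}$. By induction $\det F$ is a combination of $H$ and $K_X$ with bounded coefficients. Since $H-K_X$ and $K_X+(n+1)H$ are globally generated, we can continue with $m_{i+1}$ bounded in terms of $n$ and $i$.

By Kodaira vanishing, $G^\bullet$ is an acyclic resolution of $\Omega_X^p$. It remains a resolution after restriction to $W$. So \eqref{eq:res} factors through a subquotient of $H^0(W,G^q|_W)$. A nondegenerate variety of dimension $d$ in $\mathbb P^N$ has degree at least $N-d+1$. Hence $h^0(W,m_qH)\le m_q^n\deg W+n$, which gives the bound.
\end{proof}

Let $Y$ be nonsingular and projective of dimension $d$, let $A$ be a nef line bundle, and let $\fa\ne0$ be an ideal sheaf. On a birational model where $\fa$ becomes $\cO(-D)$, put
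\[
\lambda(A,\fa)=A^d-\vol(A-D).
\]
This number does not increase when $\fa$ is enlarged. Since $cA-D\ge c(A-D)$, we have
\begin{equation}\label{scale}
\lambda(cA,\fa)\le c^d\lambda(A,\fa)\qquad(c\ge1).
\end{equation}
If $A-D$ is nef, then
\begin{equation}\label{sum}
\lambda(A,\fa)=\sum_{i=0}^{d-1}D\cdot A^i\cdot(A-D)^{d-1-i},
\end{equation}
and every component of $D$ contributes nonnegatively to every term. The next lemma is the usual B\'ezout inequality for distinguished subvarieties.

\begin{lemma}\label{bez}
If $A$ is ample and $\fa(A)$ is globally generated, then $\sum_JA^{\dim J}\cdot J\le\lambda(A,\fa)$, where $J$ runs over the irreducible components of the zero set $V(\fa)$.
\end{lemma}
\begin{proof}
On the normalized blow-up of $\fa$, each $J$ is the image of a component $F$ of $D$, and $A-D$ is ample on the fibres of $F\to J$. So $F\cdot A^{\dim J}(A-D)^{d-1-\dim J}\ge A^{\dim J}\cdot J$. Now use \eqref{sum}.
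\end{proof}

\begin{lemma}\label{mult}
Let $H$ be very ample on $Y$, with $H-K_Y$ and $A-H$ globally generated. Let $R_N\subset H^0(Y,NA)$ be a graded linear series of codimension at most $(\lambda_0+o(1))N^d/d!$, where $\lambda_0<A^d$. Then there is an ideal $\cJ\neq0$ such that:
\begin{enumerate}
\item $R_N\subset H^0(Y,\cJ^N(NA))$ for $N\gg0$, and hence $\lambda(A,\cJ)\le\lambda_0$;
\item $\cJ((d+3)A)$ is globally generated;
\item if $\mu$ is an integer and every $R_N$ vanishes to order at least $\mu N$ along a subvariety $V$, then $\cJ$ vanishes to order at least $\mu-\codim V+1$ along $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the asymptotic multiplier ideal of the base ideals of $R_\bullet$. Then (1) is subadditivity \cite[\S11.1--11.2]{Laz}, and (3) follows by blowing up the generic point of $V$. Nadel vanishing and Castelnuovo--Mumford regularity \cite[\S9.4]{Laz} show that $\cJ(K_Y+A+(d+1)H)$ is globally generated. This gives (2).
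\end{proof}

Finally we recall a lower bound for Seshadri constants.

\begin{theorem}(\cite[Theorem 3.1]{E-K-L})\label{ekl}
Let $H$ be ample on $X$, let $Z\subsetneq X$ be closed, and let $\mu>0$. Suppose that $H^r\cdot V\ge(r\mu)^r$ for every subvariety $V\not\subset Z$ of dimension $r\ge1$. Then $H-\mu E$ is nef on the blow-up of a very general point of $X$, where $E$ is the exceptional divisor.
\end{theorem}

\section{\textbf{A Hodge--Riemann inequality along the diagonal}}

Let $S\subset X$ be nonsingular projective varieties of dimensions $k$ and $n$, with $1\le k<n$. Let $\Sigma\subset S\times X$ be the graph of the inclusion. Let $h_0$ and $\ell$ be ample line bundles on $S$ and $X$ respectively. For an ideal $\fa$ on $S\times X$, write $\fa_x$ for the ideal it generates on $\{x\}\times X$.

\begin{proposition}\label{HR}
There is a constant $\varepsilon\in(0,1)$, depending only on $n$, with the following property. Let $\fa$ be an ideal on $S\times X$ and let $\gamma\in H^{k,k}(S\times X)$. Assume:
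\begin{enumerate}
\item for very general $x\in S$ we have $\fa_x=\fp\fq$, where $\fp$ is $\fm_x$-primary of multiplicity $e$, $x\notin V(\fq)$, and $e':=\lambda(\ell,\fq)\le\varepsilon e$;
\item $\fa(h_0+\ell)$ is globally generated, and $\lambda:=\lambda(h_0+\ell,\fa)\le Be\int_Sh_0^k$;
\item $h_0\gamma=0$ and $\ell^{n-k+1}\gamma=0$;
\item $\gamma$ vanishes along every component of $V(\fa)$ other than $\Sigma$.
\end{enumerate}
Then
\[
e\,\Big|\int_\Sigma\gamma\Big|^2\le C(n,B)\int_Sh_0^k\cdot\Big|\int_{S\times X}\gamma\bar\gamma\,\ell^{n-k}\Big|.
\]
\end{proposition}

The idea is to correct $\gamma$ to an almost primitive class on a resolution of $\fa$. The correction is copied from $\mathbb P^k\times\mathbb P^n$, and it enters the Hodge--Riemann form with the wrong sign.

\begin{lemma}\label{rho}
Put $j=n-k$. There is a real homogeneous polynomial $\rho(h,z)$ of degree $k$ with $\rho(h,0)=h^k$ such that
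\begin{enumerate}
\item $(h+z)^{j+1}\rho\equiv c'z^{n+1}\pmod{h^{k+1}}$ for some constant $c'$;
\item the coefficient of $h^kz^n$ in $(-1)^k\rho^2(h+z)^j$ is a positive number $c_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h,z$ be the hyperplane classes on $\mathbb P^k\times\mathbb P^n$. Let $\rho$ span the one-dimensional primitive part of $H^{2k}$ for the class $h+z$. Then (1) is primitivity and (2) is the Hodge--Riemann relation. If $\rho=z\rho_1$, then $(h+z)^{j+1}\rho_1=0$ on $\mathbb P^k\times\mathbb P^{n-1}$, and hard Lefschetz gives $\rho_1=0$. So the coefficient of $h^k$ is nonzero, and we normalize it to be $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{HR}]
Let $Y\to S\times X$ be a projective log resolution, with $\fa\cO_Y=\cO_Y(-D)$. Put $m=n+k$ and $j=n-k$. For a number $T\ge2$ to be chosen later, put
\[
\alpha=h_0+\ell,\qquad w=\alpha-D,\qquad h=Th_0,\qquad z=-D/2,
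\]
\[
\Omega=h+2\ell+z,\qquad d=\int_Sh^k,\qquad \cE=e'd+T^{k-1}\lambda.
\]
The class $w$ is globally generated. Until the last step, the constants $C$ and those implied by $O(\cE)$ depend only on $n$.

Write $D=D_1+D_2+D_3$. Here $D_1$ consists of the components which map into $\Sigma$, $D_2$ consists of the other components which dominate $S$, and $D_3$ is the rest. By (1) there is a dense open set $S^\circ\subset S$ over which $D_3$ is empty and $D_1$ and $D_2$ are disjoint.

\smallskip
\emph{Step 1: Intersection numbers.}
On a very general fibre of $Y\to S$, the divisors $D_1$ and $D_2$ are those of $\fp$ and $\fq$. On this fibre $\ell D_1=0$ and $(-D_1)^n=-e$. The class $\ell-D_2=w+D_1$ is nef there, since it is trivial on the curves in $D_1$. So \eqref{sum} gives $D_2(\ell+w)^{n-1}\le Ce'$ on the fibre. On $Y$ it gives $D(\alpha+w)^{m-1}\le C\lambda$.

Let $M$ be a monomial of degree $m-1$ in $h,h_0,\ell,w$ and $z=(w-\alpha)/2$. If $h$ occurs fewer than $k$ times, then $|D\cdot M|\le CT^{k-1}\lambda$. Otherwise we compute on the fibre. We obtain
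\begin{equation}\label{mono}
D\cdot M=O(\cE)\quad\text{unless } M=h^kw^az^{n-1-a}\text{ for some }a,
\end{equation}
\begin{equation}\label{top}
D_2\cdot M=O(\cE)\ \text{ if } h^k\mid M,\qquad h^kz^n=-2^{-n}ed+O(\cE).
\end{equation}

\smallskip
\emph{Step 2: An almost primitive class.}
Put
\[
t=\frac1d\int_\Sigma\gamma,\qquad\gamma'=\gamma-th^k,\qquad\xi=\gamma'+t\rho(h,z),\qquad u=\tfrac12h^kD_2.
\]
The class $\gamma'$ restricts to zero on $\Sigma$, so $\gamma'D_1=0$. By (4), $\gamma D_2=\gamma D_3=0$. Also $h^kD_3=0$ and $h^{k+1}=0$. Therefore
\begin{equation}\label{gz}
\gamma'z=tu,\qquad\bar\gamma'u=0.
\end{equation}

Expand $\Omega^{j+1}\xi$ in powers of $z$. The part free of $z$ is $(h+2\ell)^{j+1}\gamma$, which is zero by (3). By \eqref{gz} and Lemma \ref{rho}(1),
\begin{equation}\label{err}
\Omega^{j+1}\xi=t\,(c'z^{n+1}+\ell z\,Q_1+u\,Q_2),
\end{equation}
where $Q_1,Q_2$ are polynomials in $h,\ell,z$ depending only on $n$ and $k$.

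Expand $\xi\bar\xi\,\Omega^j$ in the same way. The part free of $z$ is $2^j\gamma\bar\gamma\ell^j$. By \eqref{gz} and \eqref{top}, the remaining terms which contain $\gamma'$ or $\bar\gamma'$ contribute $|t|^2O(\cE)$. The other remaining terms are those of $|t|^2\rho^2\Omega^j$ which are divisible by $z$. So \eqref{mono}, \eqref{top} and Lemma \ref{rho}(2) give
\begin{equation}\label{Q}
(-1)^k\int_Y\xi\bar\xi\,\Omega^j\le2^j\Big|\int\gamma\bar\gamma\ell^j\Big|-2^{-n}c_0|t|^2ed+C|t|^2\cE.
\end{equation}

\smallskip
\emph{Step 3: The error is small in the Hodge norm.}
Fix a K\"ahler form $\omega_0$ on $Y$ and a small $\tau>0$. The class $\Omega_\tau=\Omega+\tau[\omega_0]$ is K\"ahler. For a class $\zeta$, let $\|\zeta\|$ be the $L^2$ norm of its harmonic representative for a K\"ahler metric in $\Omega_\tau$. By the Lefschetz decomposition this norm depends only on $\Omega_\tau$. It is at most the $L^2$ norm of any representative of $\zeta$. We claim that
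\begin{equation}\label{norm}
\|\Omega_\tau^{j+1}\xi\|^2\le C|t|^2\cE+o(1)\qquad(\tau\to0).
\end{equation}

Represent $h_0$ and $\ell$ by pullbacks of K\"ahler forms, and $w$ by a semipositive form. We use the same letters for these forms. Choose a metric on $\cO_Y(D)$ such that the logarithm $\psi$ of the squared norm of the canonical section satisfies $dd^c\psi=[D]+w-\alpha$. Let $g$ be a smooth nondecreasing function which is $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For large $R$ put
\[
g_R=g(\psi+R),\qquad\kappa=dg_R\wedge d^c\psi,\qquad U_R=\{\psi\le-R\},
\]
\[
\theta=w-\alpha-d(g_Rd^c\psi)=(1-g_R)(w-\alpha)-\kappa.
\]
The form $\kappa$ is semipositive and $\kappa^2=0$. As $R\to\infty$ we have $g_Rd^c\psi\to d^c\psi$ in $L^1$, so $\kappa\to[D]$ weakly. The form $\theta$ is smooth, is supported in $U_R$, and represents $2z$. The form
\[
\omega=h+2\ell+\tfrac12(1+g_R)(w-\alpha)+\tfrac12\kappa+\tau\omega_0
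\]
equals $h+2\ell+(w-\alpha)-\theta/2+\tau\omega_0$, so it is closed and represents $\Omega_\tau$. With $G=h+\ell+w+\tau\omega_0$ we have
\[
\tfrac12(G+\kappa)\le\omega\le2(G+\kappa).
\]
Thus $\omega$ is K\"ahler, and $h,h_0,\ell,w,\kappa,\theta$ have pointwise $\omega$-norm at most $C$. So do the forms representing $Q_1$ and $Q_2$.

If $\eta$ is a product of $a$ of the semipositive forms $h,\ell,\alpha,w,w+\kappa,\tau\omega_0$, then
\[
|\eta|^2\omega^m\le C|\eta|\,\omega^m\le C\eta\wedge\omega^{m-a}.
\]
We integrate such expressions over $U_R$ and let $R\to\infty$. The terms without $\kappa$ tend to $0$, and in the other terms $\kappa$ is replaced by $D$. By \eqref{mono},
\[
\limsup_R\|\ell\wedge\theta\|^2_{L^2}\le C\,D\cdot\ell\,G^{m-2}\le C\cE+o(1).
\]
On $U_R$ we have $|\theta^{n+1}|\le C(|\alpha|+|w^n\wedge(w+\kappa)|)$, so in the same way
\[
\limsup_R\|\theta^{n+1}\|^2_{L^2}\le C\,D\cdot(\alpha G^{m-2}+w^nG^{k-1})\le C\cE+o(1).
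\]

To represent $u$, choose $\varphi\in C_c^\infty(S^\circ)$ with $0\le\varphi\le2$ and $\int_S\varphi h^k=d$. The form $\varphi h^k$ is closed, since it has top degree on $S$. For large $R$, over a neighbourhood of the support of $\varphi$, the set $U_R$ is the disjoint union of a part near $D_1$ and a part near $D_2$. Let $\theta_2$ be $\theta$ on the second part and $0$ elsewhere. We have $\theta+[D]=dd^cf(\psi+R)$, where $f'=1-g$ and $f(0)=0$. The function $f(\psi+R)$ is supported in $U_R$, so it splits in the same way. Hence $\varphi h^k\wedge(\theta_2+[D_2])$ is exact, and $\varphi h^k\wedge\theta_2$ represents $-2u$. By \eqref{top},
\[
\limsup_R\|\varphi h^k\wedge\theta_2\|_{L^2}^2\le C\,D_2\cdot h^kG^{n-1}\le C\cE+o(1).
\]

These three estimates bound the norm of \eqref{err}. Finally, $(\Omega_\tau^{j+1}-\Omega^{j+1})\xi$ is represented by the product of $\tau\omega_0$ with a form whose pointwise norm is bounded independently of $R$ and $\tau$. Its squared norm is $O(\tau)$. This proves \eqref{norm}.

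\smallskip
\emph{Step 4: Conclusion.}
Write $\xi=\xi_0+\Omega_\tau\xi_1$ with $\xi_0$ primitive. Since $m-2k=j$, we have $\Omega_\tau^{j+2}\xi_1=\Omega_\tau^{j+1}\xi$. The pointwise Lefschetz isomorphism gives $\|\xi_1\|\le C\|\Omega_\tau^{j+1}\xi\|$. The Hodge--Riemann relation for $\xi_0$ now gives
\[
(-1)^k\int_Y\xi\bar\xi\,\Omega_\tau^j\ge(-1)^k\int_Y\xi_1\bar\xi_1\Omega_\tau^{j+2}\ge-C\|\Omega_\tau^{j+1}\xi\|^2.
\]
Let $\tau\to0$ and use \eqref{Q} and \eqref{norm}. We get
\[
|t|^2\big(2^{-n}c_0ed-C\cE\big)\le2^j\Big|\int\gamma\bar\gamma\ell^j\Big|.
\]
By (1) and (2), $\cE\le(\varepsilon+B/T)ed$. Choose $\varepsilon$ in terms of $n$, and $T$ in terms of $n$ and $B$, so that $C\cE\le2^{-n-1}c_0ed$. Since $|t|^2d=|\int_\Sigma\gamma|^2/d$ and $d=T^k\int_Sh_0^k$, the proposition follows.
\end{proof}

\section{\textbf{A sublinear bound on the primitive cohomology}}

In this section $X$ is any nonsingular projective $n$-fold, $H$ is admissible, and $v=H^n$. Degrees, primitive classes and the sets $Z_{r,s}$ are taken with respect to $H$. Cutting by hyperplanes through a given point shows that
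\begin{equation}\label{cut}
\text{a subvariety of dimension $\ge r$ and degree $\le s$ lies in $Z_{r,s}$.}
\end{equation}
Let $p_1,p_2$ be the projections of $X\times X$, let $H_i=p_i^*H$, and let $\Delta$ be the diagonal. Put $c=4n+6$, and let $\varepsilon$ be as in Proposition \ref{HR}.

\begin{proposition}\label{ker}
There are positive integers $a_0$ and $C_0$, depending only on $n$, with the following property. Suppose that $Z_{1,s}\ne X$, and let $\sigma\ge n$ be an integer with $C_0\sigma^n\le s$. Put $A=c(a_0\sigma H_1+H_2)$. Then there is an ideal $\fa$ on $X\times X$ such that:
\begin{enumerate}
\item $\fa(A)$ is globally generated and $\lambda(A,\fa)\le C\sigma^{2n}v$;
\item for very general $x$ we have $\fa_x=\fp\fq$, where $\fp$ is $\fm_x$-primary of multiplicity at least $\sigma^n$, $x\notin V(\fq)$, and $\lambda(cH,\fq)\le\varepsilon\sigma^n$;
\item $\Delta$ is the only component of $V(\fa)$ which dominates both factors.
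\end{enumerate}
\end{proposition}
\begin{proof}
Choose $a_0$ so that $\eta=(1+4/a_0)^n-1$ satisfies $(3c)^n\eta\le\varepsilon$. Put $a=a_0\sigma$, $A_0=aH_1+H_2$ and $Z=Z_{1,s}$. By \eqref{cut}, $v>s$. The constant $C_0$ is taken large enough for the inequalities below.

Let $R_N\subset H^0(NA_0)$ consist of the sections which vanish to order at least $3\sigma N$ along $\Delta$. Since $T_X(H)$ is globally generated, $\Omega_X$ is a subsheaf of $\cO_X(H)^{\oplus n}$. Hence
\begin{equation}\label{codim}
\begin{split}
\codim R_N&\le\sum_{i<3\sigma N}h^0\big(\operatorname{Sym}^i\Omega_X\otimes\cO_X((a+1)NH)\big)\\
&\le\binom{3\sigma N+n-1}{n}h^0\big((a+1+3\sigma)NH\big)\\
&\le\big((3\sigma)^n(1+\eta)a^nv+o(1)\big)\frac{N^{2n}}{(n!)^2}.
\end{split}
\end{equation}
As $A_0^{2n}=\binom{2n}na^nv^2$, Lemma \ref{mult} applies. It gives an ideal $\cJ\subset I_\Delta^{2\sigma}$ such that $\cJ(\frac c2A_0)$ is globally generated and $\lambda(A_0,\cJ)\le C\sigma^{2n}v$.

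Let $x$ be very general, and let $R_N(x)\subset H^0(X,NH)$ be the restriction of $R_N$ to $\{x\}\times X$. Its dimension is the rank of the subsheaf of $\cO_X(aNH)\otimes H^0(NH)$ generated by $R_N$. This subsheaf embeds in a sum of that many copies of $\cO_X(aNH)$. So $\dim R_N\le\dim R_N(x)\cdot h^0(aNH)$, and \eqref{codim} gives
\begin{equation}\label{fibre}
\dim R_N(x)\ge\big(v-(3\sigma)^n(1+\eta)-o(1)\big)N^n/n!.
\end{equation}
In particular $\lambda(H,\cJ_x)\le C\sigma^n$. By \eqref{scale} and Lemma \ref{bez}, every component of $V(\cJ_x)$ has degree at most $s$. So the components of positive dimension lie in $Z$, and \emph{every point of $V(\cJ_x)\setminus Z$ is isolated}. This applies to $x$. Write $\cJ_x=\fp_0\fq_0$, with $\fp_0$ $\fm_x$-primary and $x\notin V(\fq_0)$.

We next show that $\fq_0$ is small. Let $E$ be the exceptional divisor over $x$, let $D_0$ be the divisor of $\fq_0$ on a resolution, and put $H'=H-3\sigma E$. By Theorem \ref{ekl}, $H-6\sigma E=2H'-H$ is nef. The sections in $R_N(x)$ lie in $\fm_x^{3\sigma N}\fq_0^N$, and $H'^n=v-(3\sigma)^n$. So \eqref{fibre} gives $\lambda(H',\fq_0)\le\eta(3\sigma)^n$.

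The sheaf $\cJ_x(\frac c2H)$ is globally generated, and $\frac c2H-D_0$ is trivial on curves over $x$. So $\frac c2H-D_0$ is nef, and hence so are $cH-D_0$ and $cH'-D_0$. Since $D_0$ is disjoint from $E$, \eqref{sum} and \eqref{scale} give
\begin{equation}\label{small}
\lambda(cH,\fq_0)=\lambda(cH',\fq_0)\le c^n\eta(3\sigma)^n\le\varepsilon\sigma^n.
\end{equation}
An isolated zero of $\fq_0$ contributes its multiplicity to \eqref{sum}. So $\fq_0$ has order less than $\sigma$ at every isolated zero.

For an ideal $\fb$ on $X\times X$, let $\partial\fb$ be generated by $\fb$ and its first derivatives in the directions of the first factor. If $\fb(iH_1+i'H_2)$ is globally generated, then so is $(\partial\fb)((i+1)H_1+i'H_2)$, by Lemma \ref{adm}(2). Put $\fa=\partial^\sigma\cJ$. Then $\fa(A)$ is globally generated and $\cJ\subset\fa\subset I_\Delta^\sigma$. With \eqref{scale} and \eqref{small}, this proves (1) and (2).

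By (2), $\Delta$ is a component of $V(\fa)$. Suppose that another component $J$ dominates both factors, and let $(x,y)\in J$ be very general. Then $y\ne x$ and $y\notin Z$, so $y$ is an isolated zero of $\fq_0$. Hence $\dim J=n$, and $\cJ$ has order less than $\sigma$ along $J$. Since $p_2|_J$ is \'etale at $(x,y)$, the directions of the first factor span the normal space of $J$ there. So some derivative of order less than $\sigma$ in these directions, of some local section of $\cJ$, does not vanish on $J$. This contradicts $J\subset V(\fa)$.
\end{proof}

We first prove the theorem for the locus of curves.

\begin{theorem}\label{curves}
Let $1\le k<n$ and $s\ge1$. Then
\[
\dim\ker\big(P^k(X)\to H^k(Z_{1,s},\mathbb C)\big)\le Cv\,s^{-\frac{n-k}{3n-k}}.
\]
If $Z_{1,s}\ne X$, the same bound holds for $h^{k,0}(X)$.
\end{theorem}
\begin{proof}
We may assume that $Z=Z_{1,s}\ne X$. By Lemma \ref{res} we may also assume that $s$ is larger than any given constant. Put $\sigma=\lfloor s^{1/(3n-k)}\rfloor$. Since $3n-k>n$, Proposition \ref{ker} gives an ideal $\fa$.

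Let $J\ne\Delta$ be a component of $V(\fa)$ of dimension at least $n$. By Proposition \ref{ker}(3), $p_i(J)\neq X$ for some $i$. The general fibre of $p_i|_J$ then has positive dimension. If its degree is at most $s$, then $p_{3-i}(J)\subset Z$ by \eqref{cut}. Otherwise
\[
s\deg p_i(J)\le(H_1+H_2)^{\dim J}\cdot J.
\]
Let $W$ be the union of the sets $p_i(J)$ which arise in the second case. By Lemma \ref{bez},
\begin{equation}\label{W}
\deg W\le C\sigma^{2n}v/s\le Cv\,\sigma^{k-n}.
\end{equation}
Every component $J\ne\Delta$ with $\dim J\ge n$ now has two properties:
\begin{enumerate}
\item[(a)] one of $p_1(J)$ and $p_2(J)$ lies in $Z\cup W$;
\item[(b)] if $p_1(J)=X$, then $p_2(J)\subset W$.
\end{enumerate}

Let $V_0$ be either the kernel in the statement or $H^{k,0}(X)$. In both cases $V_0\subset P^k(X)$. Let $V\subset V_0$ consist of the classes which vanish along $W$, and put $b=\dim V$. By Lemma \ref{res} and \eqref{W}, it suffices to show that $b\le Cv\,\sigma^{k-n}$.

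The space $V$ is the sum of its Hodge components. By the Hodge--Riemann relations, it has a basis $\beta_1,\dots,\beta_b$ of classes of pure type such that
\[
\epsilon_i\int_X\beta_i\bar\beta_{i'}H^{n-k}=\delta_{ii'},\qquad|\epsilon_i|=1.
\]
Let $S$ be the intersection of $n-k$ very general members of $|H|$, and put
\[
\gamma=\sum_i\epsilon_i\,p_1^*(\beta_i|_S)\cdot p_2^*\bar\beta_i\in H^{k,k}(S\times X).
\]
Then $\int_\Sigma\gamma=b$ and $|\int\gamma\bar\gamma H_2^{n-k}|\le b$.

We apply Proposition \ref{HR} to $\fa\cO_{S\times X}$, with $h_0=ca_0\sigma H|_S$ and $\ell=cH$. Hypothesis (1) holds with $e\ge\sigma^n$. Since $A-ca_0\sigma H_1$ is nef, \eqref{sum} gives
\[
\lambda(h_0+\ell,\fa\cO_{S\times X})\le(ca_0\sigma)^{k-n}\lambda(A,\fa)\le C\sigma^{n+k}v.
\]
As $\int_Sh_0^k=(ca_0\sigma)^kv$, hypothesis (2) holds with $B$ depending only on $n$.

By the Lefschetz theorem, the Gysin map $H^{k+2}(S)\to H^{2n-k+2}(X)$ is injective. It sends $H\beta_i|_S$ to $H^{n-k+1}\beta_i=0$. This and primitivity give (3).

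For (4), consider $J\cap(S\times X)$, where $J\neq\Delta$ is a component of $V(\fa)$. If $\dim J<n$, this set has dimension less than $k$, so every class of degree $2k$ vanishes along it. Let $\dim J\ge n$. If $V_0$ is the kernel, then all $\beta_i$ and $\bar\beta_i$ vanish along $Z\cup W$, and we use (a). If $V_0=H^{k,0}(X)$ and $p_1(J)=X$, we use (b). If $V_0=H^{k,0}(X)$ and $p_1(J)\ne X$, then $p_1(J)\cap S$ has dimension less than $k$, so holomorphic $k$-forms vanish along it.

Proposition \ref{HR} now gives $\sigma^nb^2\le C\sigma^kv\,b$, as required.
\end{proof}

To pass from curves to subvarieties of higher dimension we need one more lemma.

\begin{lemma}\label{star}
Let $t\ge1$ be an integer with $((n+3)(2n+1)t)^n\le s$, and let $1\le r\le n$. For $x\notin Z_{r,s}$, the union $U_x$ of the curves of degree at most $t$ through $x$ has dimension less than $r$.
\end{lemma}
\begin{proof}
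Put $\mu=(2n+1)t$. By \eqref{cut}, $v>s>\mu^n$. Apply Lemma \ref{mult} to $R_N=H^0(\fm_x^{\mu N}(NH))$. By \eqref{scale} and Lemma \ref{bez}, the components of $V(\cJ)$ have degree at most $((n+3)\mu)^n\le s$. So those which contain $x$ have dimension less than $r$.

Let $\Gamma\ni x$ be an irreducible curve of degree at most $t$, and let $0\ne f\in R_N$ have order $i$ along $\Gamma$. Applying $i$ suitable operators from Lemma \ref{adm}(2), we get a section of $(N+i)H$ which is nonzero on $\Gamma$ and has order at least $\mu N-i$ at $x$. Thus $\mu N-i\le(N+i)t$, which gives $i\ge nN$. By Lemma \ref{mult}(3), $\Gamma\subset V(\cJ)$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a nonsingular projective $n$-fold and let $H$ be admissible. Let $0\le k<n$, $s\ge1$ and $\delta=\frac1{n(2k+3)}$. Then
\[
\dim\ker\big(P^k(X)\to H^k(Z_{n-k,s},\mathbb C)\big)\le CH^ns^{-\delta}.
\]
If $Z_{n-k,s}\ne X$, the same bound holds for $h^{k,0}(X)$.
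\end{theorem}
\begin{proof}
Put $r=n-k$ and $Z=Z_{r,s}$. We may assume that $Z\ne X$, so that $v>s$. This settles $k=0$. Let $k\ge1$. By Lemma \ref{res} we may assume that $s$ is large. Let $t$ be the largest integer allowed in Lemma \ref{star}, so that $s^{1/n}\le Ct$.

Let $X'$ be the intersection of $r-1$ general members of $|nH|$. It is nonsingular of dimension $k+1$, and $X'\not\subset Z$. We claim that $U_x\cap X'$ is finite for \emph{every} $x\notin Z$. The sets $U_x$ form a constructible family over a base of dimension $n$. Containing a given variety of positive dimension imposes at least $n+1$ conditions on $|nH|$. So a general member of $|nH|$ lowers the dimension of all the positive dimensional sets in the family at once. Repeating this $r-1$ times and using Lemma \ref{star} proves the claim. Consequently every curve of degree at most $t$ on $X'$ lies in $Z$.

By adjunction and Lemma \ref{adm}(1), the bundle $(n^2+2n+3)H|_{X'}$ is admissible on $X'$. Its volume is at most $Cv$, and the set $Z_{1,t}$ of $X'$ is contained in $Z$. By the Lefschetz theorem, restriction embeds $P^k(X)$ in $P^k(X')$ and $H^{k,0}(X)$ in $H^{k,0}(X')$. So Theorem \ref{curves} for $X'$ bounds both dimensions by $Cv\,t^{-1/(2k+3)}\le Cv\,s^{-\delta}$.
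\end{proof}

The Main Theorem follows by taking $H=mK_X$ as in Lemma \ref{adm} and replacing $s$ by $m^{n-k}s$.

\begin{corollary}\label{betti}
Let $K_X$ be ample and let $s\ge1$.
\begin{enumerate}
\item If $k<n$ and $X$ contains no $(n-k)$-fold of canonical degree at most $s$, then $b_k(X)\le CK_X^n\,s^{-1/(n(2k+3))}$.
\item If $X$ contains no curve of canonical degree at most $s$, then $\sum_{k\ne n}b_k(X)\le CK_X^n\,s^{-1/(2n+1)}$.
\item If $X$ is not covered by curves of canonical degree at most $s$, then $\sum_{k<n}h^{k,0}(X)\le CK_X^n\,s^{-1/(2n+1)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $H=mK_X$. For $k<n$ we have $b_{2n-k}=b_k=\sum_{i\ge0}\dim P^{k-2i}(X)$. In (1), all the sets $Z_{r,s}$ with $r\ge n-k$ are empty by \eqref{cut}, and we apply Theorem \ref{main}. For (2) and (3) apply Theorem \ref{curves}, and use $v>s$ in degree $0$.
\end{proof}

\begin{example}\label{sharp}
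Let $C_g$ be a curve of genus $g\geq2$, let $1\le k<n$, and put $X=C_2^{n-k}\times C_g^k$. Then $h^{k,0}(X)\ge g^k\ge K_X^n/(2^nn!)$. Every subvariety of dimension $n-k+1$ dominates a factor $C_g$, so its degree is at least $2g-2$. Hence $n-k$ cannot be replaced by $n-k+1$ in the Main Theorem. For $X=C_g^n$, every curve has degree at least $2g-2$, while $b_{n-1}\ge K_X^n/(n!(2g-2))$. So the decay in Corollary \ref{betti}(2) cannot be faster than $1/s$.
\end{example}

\section{\textbf{Inequalities of Chern classes}}

Let $K_X$ be ample. By the Hirzebruch--Riemann--Roch theorem, $\chi^p=\chi(X,\Omega_X^p)$ is a universal linear combination of Chern numbers. In this section $\epsilon(s)$ denotes $Cs^{-1/(2n+1)}$, for a suitable $C$ depending only on $n$.

\begin{theorem}\label{chern}
Suppose that $X$ contains no curve of canonical degree at most $s$, where $s\ge1$. This holds, for instance, if $K_X$ is numerically divisible by an integer greater than $s$. Then
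\[
(-1)^{n-p}\chi^p\ge-\epsilon(s)K_X^n\quad(0\le p\le n),\qquad(-1)^nc_n\ge-\epsilon(s)K_X^n.
\]
For $p=0$ it is enough that $X$ is not covered by such curves.
\end{theorem}
\begin{proof}
The number $(-1)^{n-p}\chi^p$ differs from $h^{p,n-p}\ge0$ by at most $\sum_{q\ne n-p}h^{p,q}$. Apply Corollary \ref{betti}(2), or (3) when $p=0$. Summing over $p$ gives the inequality for $c_n$.
\end{proof}

Keep the hypothesis of Theorem \ref{chern}.

\smallskip
\textbf{For nonsingular $3$-folds.}
We have $\chi^1=c_1c_2/24-c_3/2$. Yau's inequality \cite{Yau} says that $-c_1c_2\ge\frac38K_X^3$. Therefore
\[
c_3\le\tfrac1{12}c_1c_2+\epsilon(s)K_X^3\le\big(-\tfrac1{32}+\epsilon(s)\big)K_X^3.
\]
So there is an absolute constant $s_0$ such that every threefold with $K_X$ ample and $\chi_{top}(X)\ge0$ contains a curve of degree at most $s_0$. In particular the divisibility of $K_X$ is bounded on this part of Hunt's region.

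\smallskip
\textbf{For nonsingular $4$-folds.}
Put $\Phi=-c_1^4+4c_1^2c_2+3c_2^2$. Then
\begin{align*}
720\chi^0&=\Phi+c_1c_3-c_4,\\
180\chi^1&=\Phi-14c_1c_3-31c_4,\\
120\chi^2&=\Phi-19c_1c_3+79c_4.
\end{align*}
Hence
\[
\max\{c_4-c_1c_3,\ 19c_1c_3-79c_4\}-\epsilon(s)c_1^4\le\Phi\le14c_1c_3+31c_4+\epsilon(s)c_1^4.
\]

\smallskip
\textbf{For general dimension $n$.}
By \cite{D-S}, the Chern ratios of all $n$-folds with ample canonical bundle lie in a bounded polyhedron. Let $\Pi_n$ be the part of it where $(-1)^{n-p}\chi^p/K_X^n\ge0$ for all $p$. By Theorem \ref{chern}, a manifold whose Chern ratios violate one of these inequalities by $\eta>0$ contains a curve of degree at most $C\eta^{-(2n+1)}$. If the inequality is the one with $p=0$, such curves cover the manifold. In particular, along any sequence in which the divisibility of $K_X$ tends to infinity, every limit point of the Chern ratios lies in $\Pi_n$.

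\begin{thebibliography}{E-K-L}

\bibitem[A-W]{A-W} D. Arapura, B. Wang: \emph{Perverse sheaves on varieties with large fundamental groups}, arXiv preprint (2021).

\bibitem[C-L]{C-L} M.-C. Chang, A. Lopez: \emph{A linear bound on the Euler number of threefolds of Calabi--Yau and of general type}, Manuscripta Math. 105 (2001), 47--67.

\bibitem[Dem]{Dem} J.-P. Demailly: \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993), 323--374.

\bibitem[D-S]{D-S} R. Du, H. Sun: \emph{Inequalities of Chern classes on nonsingular projective $n$-folds of Fano and general type with ample canonical bundle}, arXiv preprint (2017).

\bibitem[E-K-L]{E-K-L} L. Ein, O. K\"uchle, R. Lazarsfeld: \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

\bibitem[Gro]{Gro} M. Gromov: \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), 263--292.

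\bibitem[Hun]{Hun} B. Hunt: \emph{Complex manifold geography in dimension 2 and 3}, J. Differential Geom. 30 (1989), 51--153.

\bibitem[Kol]{Kol} J. Koll\'ar: \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[Laz]{Laz} R. Lazarsfeld: \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Per]{Per} U. Persson: \emph{Chern invariants of surfaces of general type}, Compositio Math. 43 (1981), 3--58.

\bibitem[Voj]{Voj} P. Vojta: \emph{Mordell's conjecture over function fields}, Invent. Math. 98 (1989), 115--138.

\bibitem[Xu]{Xu} K. Xu: \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

\bibitem[Yau]{Yau} S.-T. Yau: \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.

\bibitem[Zha]{Zha} D.-Q. Zhang: \emph{Small bound for birational automorphism groups of algebraic varieties}, with an appendix by Y. Kawamata, arXiv:math/0609083.

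\end{thebibliography}
\end{document}
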